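\documentclass[11pt,a4paper]{article}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm-main}{Theorem~\ref{thm:main}}
\newtheorem*{thm-tiles}{Theorem~\ref{thm:tiles}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\la}{\mathsf{a}}
\newcommand{\lb}{\mathsf{b}}
\newcommand{\lo}{\mathsf{o}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}
\title{Minimal aperiodic tilings of hyperbolic spaces and groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

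\begin{abstract}
We prove that every one-ended hyperbolic group has a subshift of finite type on which it acts both minimally and freely. It follows that, for every $n\geq 2$, there is a finite set of tiles with matching rules whose tilings of $\Hyp^n$ are all repetitive, all have the same patches, and have no symmetry. The subshift is built from a substitution acting on horospheres, along which we run a minimal Turing machine.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\M$ be a Euclidean space $\E^n$ or a hyperbolic space $\Hyp^n$, and fix a finite set of tiles of $\M$ together with matching rules. The tilings which obey these rules form a compact space, which we suppose nonempty. A group acts on it: the translations in the Euclidean case, all the isometries in the hyperbolic case. The tile set is \emph{strongly aperiodic} if this action is free, and \emph{minimal} if every orbit is dense. By Gottschalk's theorem (see \cite[Section~3]{BH}), minimality means that a patch seen in one of the tilings is seen in all of them, inside every large enough ball. Thus strong aperiodicity only forbids symmetries, whereas a minimal tile set determines its tilings up to local isomorphism.

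The Penrose tiles have both properties. Their minimality comes from a primitive substitution, and Mozes \cite{Mo} and Goodman-Strauss \cite{GS98} showed that substitutions of the Euclidean plane can be enforced by matching rules in great generality. Even there, minimality of the whole tiling space is a delicate matter. Rules which force a hierarchy usually allow exceptional tilings, in which an infinite part of the hierarchy is decorated freely. Durand and Romashchenko \cite{DR} gave a general method to deal with them on $\Z^2$.

B\'edaride and Hilion \cite{BH} looked for the same mechanism in the hyperbolic plane, and proved that it does not exist: no tiling of $\Hyp^2$ is generated by a primitive topological substitution. They also gave a non-primitive substitution which fills $\Hyp^2$ with concentric annuli around a source tile.

Strong aperiodicity alone is by now well understood in negative curvature. Goodman-Strauss \cite{GS05} found a strongly aperiodic tile set in $\Hyp^2$. For a finitely generated group, the counterpart of a tile set is a subshift of finite type. Cohen and Goodman-Strauss \cite{CG} built strongly aperiodic ones on surface groups, and Cohen, Goodman-Strauss and Rieck \cite{CGR} did so on all one-ended hyperbolic groups. These constructions follow an idea of Kari \cite{Ka96}: a density is multiplied by a prescribed factor from each horosphere to the next, and has to stay bounded. Only averages are controlled, so this method does not give minimality. Hierarchical constructions in $\Hyp^2$ are given in \cite{Mg,GS10,BCT}. Subshifts of finite type which are both minimal and strongly aperiodic are known on $\Z^2$, on the solvable Baumslag--Solitar groups \cite{AS} and on the products $F_n\times\Z$ \cite{ABH}. To our knowledge none was known on any infinite hyperbolic group.

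\medskip

This paper addresses the following question: {\em can local rules force a single repetitive and aperiodic pattern in a negatively curved space?} The answer is positive, in the largest possible class of hyperbolic groups.

\begin{thm-main}
A hyperbolic group has a minimal strongly aperiodic subshift of finite type if and only if it has at most one end.
\end{thm-main}

The group may have torsion, and the stabilizers we obtain are trivial, not merely finite. Applied to lattices, the theorem gives:

\begin{thm-tiles}
For every $n\geq 2$ there is a finite set of marked polytopes of $\Hyp^n$, with matching rules, which is minimal and strongly aperiodic.
\end{thm-tiles}

The proof has three parts. First we label each horosphere by a local rule applied to the horosphere above it. This is a substitution in the spirit of the non-primitive examples of \cite{BH}, with its source at infinity. Such a substitution always contains a minimal subshift of finite type. Next we design the substitution so that it draws in the group a family of well separated sheets, each of which looks like a piece of a horocyclic tiling of $\Hyp^2$. Finally we show that threads running down a sheet can serve as a pushdown stack. With two stacks we run a Turing machine, one step on each horosphere. We use the machine of Cassaigne, Ollinger and Torres-Avil\'es \cite{COT}, which has no periodic orbit and is itself minimal.

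The main difficulty comes from the exceptional configurations. They may contain a sheet or a thread coming from infinity, and infinitely many horizontal signals which nothing determines. We arrange that every combination of such features is imitated in every other configuration.

Several ideas are borrowed. The coding of horospheres goes back to Cannon \cite{Ca}, Gromov \cite{Gr} and Coornaert--Papadopoulos \cite{CP}, and the use of connected horospheres to \cite{CGR}. Running one step of a machine on each horosphere is due to Kari \cite{Ka08}, and to Bartholdi \cite{Ba} for hyperbolic groups; they store the tape in averages, whereas we store it exactly. Our sheets are a finite-state version of the planes of Bonk and Kleiner \cite{BK}, obtained by straightening arcs as in Mackay \cite{Ma}. The idea of planting copies of exceptional patterns comes from \cite{DR}. We do not use the main theorem of \cite{CGR}, so we also obtain a new proof of it.

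The only properties of the machine that we need are reversibility and minimality. We do not know which minimal subshifts of $\Z$ can be read along the horospheres of a minimal subshift of finite type. For instance, can every effectively closed one be obtained as a factor in this way?

\medskip

Here is the plan. Section~\ref{sec:back} fixes the vocabulary and deduces Theorem~\ref{thm:tiles} from Theorem~\ref{thm:main}. Section~\ref{sec:horo} describes horospheres, and Section~\ref{sec:subst} the substitutions which act on them. The sheets are built in Section~\ref{sec:sheets}. The subshift is defined in Section~\ref{sec:X}, and Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}. The appendix contains the proof of a standard lemma stated in Section~\ref{sec:horo}.

\section{Subshifts and tilings}\label{sec:back}

\subsection{Background}

Let $G$ be a finitely generated group with a word metric $d$. A {\bf configuration} is a map $x$ from $G$ to a finite alphabet, and $G$ acts on configurations by $(gx)(y)=x(g^{-1}y)$. A {\bf pattern} is the restriction of a configuration to a finite set, considered up to left translation. A {\bf local rule} is a condition on the patterns seen in the balls of some fixed radius. The configurations which satisfy a local rule form a {\bf subshift of finite type}, or SFT. By compactness, an SFT is nonempty as soon as its rule can be satisfied on arbitrarily large balls.

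A nonempty SFT is {\bf strongly aperiodic} if $G$ acts freely on it. It is {\bf minimal} if each pattern of each of its configurations occurs in all its configurations. By compactness again, such a pattern then occurs in every ball of large enough radius.

\subsection{From subshifts to tilings}

A {\bf marked polytope} of $\Hyp^n$ is a compact polytope carrying a letter and a figure with no symmetry. {\bf Matching rules} prescribe, by a finite list, which marked polytopes may be adjacent along a facet and in which relative position.

\begin{thm}\label{thm:tiles}
For every $n\geq 2$ there is a finite set of marked polytopes of $\Hyp^n$, with matching rules, which is minimal and strongly aperiodic.
\end{thm}

\begin{proof}[Proof, assuming Theorem~\ref{thm:main}]
Let $G$ be a torsion-free cocompact lattice in the isometry group of $\Hyp^n$ \cite{Bo}. It is hyperbolic and one-ended, so it has a minimal strongly aperiodic SFT $X$. Let $\Pi$ be a Dirichlet polytope of $G$, and let $S$ be the generating set formed by the elements $s$ such that $s\Pi$ shares a facet with $\Pi$. After replacing letters by patterns on a large ball, $X$ is defined by a list of allowed triples $(x(g),s,x(gs))$ with $s\in S$.

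Take one marked copy of $\Pi$ for each letter. The matching rule is that if $\gamma\Pi$ is a tile with letter $a$, then for each $s\in S$ the polytope $\gamma s\Pi$ is a tile, with a letter $a'$ such that $(a,s,a')$ is allowed. A tiling which contains $\gamma\Pi$ then contains all the $\gamma g\Pi$, $g\in G$, and these cover $\Hyp^n$. So the tilings are exactly the isometric images of the tiling $G\Pi$ lettered by some $x\in X$. They are repetitive and have the same patches because $X$ is minimal. A symmetry of the tiling $G\Pi$ preserves the figures, hence belongs to $G$ and fixes $x$. It is therefore trivial.
\end{proof}

\section{Horospheres}\label{sec:horo}

Until the end of the paper $G$ is a one-ended hyperbolic group; see \cite{BrH} for the basic theory. We fix an ordered finite symmetric generating set, an integer $\delta\geq1$ such that geodesic triangles are $\delta$-thin, and an integer $R_0\geq 10\delta$ such that $G$ has a presentation with relators of length at most $R_0$.

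\subsection{Depth functions}

\begin{defn}
A {\bf depth function} is a map $h:G\to\Z$ which, on each ball of radius $R_0$, is equal up to an additive constant to the distance from some element outside this ball.
\end{defn}

Any limit of the functions $d(o,\cdot)-d(o,1)$, as $o$ goes to infinity, is a depth function. We picture the depth as increasing downwards. A path is {\bf rising} if $h$ decreases by $1$ at each step, and {\bf falling} if it increases by $1$. Since $h$ is $1$-Lipschitz, such paths are geodesic. A {\bf falling line} is a bi-infinite falling path.

\begin{lem}\label{lem:depth}
There is an integer $c$ such that the following holds for every depth function $h$.
\begin{enumerate}[(i)]
\item A rising ray starts from every element, and all rising rays converge to the same point $\xi\in\partial G$. Every other point of $\partial G$ is the endpoint of a falling line.
\item If $\gamma,\gamma'$ are rising rays starting at the same depth, then
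$$d(\gamma(t),\gamma'(t))\leq\max\{d(\gamma(0),\gamma'(0))-2t,\,0\}+c.$$
\item If $g,g',g''$ have the same depth, then $d(g,g'')\leq\max\{d(g,g'),d(g',g'')\}+c$.
\item The falling paths starting at $g$ are determined by the restriction of $h-h(g)$ to the ball of radius $c$ centered at $g$.
\end{enumerate}
\end{lem}

The proof is given in the appendix. We denote by $p(g)$ the first neighbor of $g$, in the order of the generators, whose depth is $h(g)-1$.

\subsection{Cells}

One-endedness is used only through the following result.

\begin{thm}[Bestvina--Mess \cite{BM}, Bowditch \cite{Bw}, Swarup \cite{Sw}]\label{thm:boundary}
The boundary $\partial G$ is connected, locally connected, and has no cut point.
\end{thm}

Fix a visual metric on $\partial G$ based at $1$, and $\eta>0$ such that the two ends of any geodesic line through $1$ are more than $2\eta$ apart. By local connectedness there is an integer $k$ with the following property. For each $w\in G$ of length $k$, the endpoints of the geodesic rays from $1$ through $w$ lie in a continuum $V_w$ of diameter less than $\eta$, not reduced to a point.

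Let $h$ be a depth function. An element $v$ is {\bf fertile} if a falling ray starts at $v$. Its {\bf cell} is then
$$V(v)=u\,V_{u^{-1}v},\qquad\text{where } u=p^k(v).$$
The cell contains the endpoints of the falling rays starting at $v$. The {\bf germ} of $v$ is the function $b\mapsto h(vb)-h(v)$ on the ball of radius $c+k$ centered at $1$. It determines whether $v$ is fertile, and determines $v^{-1}V(v)$. In particular there are finitely many cells up to translation. Two fertile elements of the same depth {\bf touch} if their cells intersect. Two sets of such elements touch if an element of one touches an element of the other.

Let $L$ be a positive integer, to be chosen shortly. The {\bf rows} are the level sets of $h$ whose depth is a multiple of $L$, and their elements are called {\bf vertices}. The map $P=p^L$ sends each row to the preceding one. For a fertile vertex $v$, let $U(v)$ be the set of fertile vertices of the next row whose cell meets $V(v)$. The words ``connected'' and ``path'', applied to sets of fertile vertices, refer to the touching relation.

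\begin{lem}\label{lem:cells}
There is an integer $K\geq c+k$, independent of $h$ and $L$, with the following properties.
\begin{enumerate}[(i)]
\item Every vertex is within distance $K$ of a fertile vertex of its row. Touching vertices are within distance $K$. The set of fertile vertices of a row is connected.
\item The set $U(v)$ is finite, connected, of diameter at least $2L-K$, and $d(P(w),v)\leq K$ for all $w\in U(v)$.
\item If $v$ and $v'$ touch, then $U(v)$ and $U(v')$ intersect. If they lie in the same row and do not touch, then $U(v)$ and $U(v')$ are at distance at least $2L-K$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $v$ be fertile and $u=p^k(v)$. The element $u$ lies on a geodesic line from $\xi$ to a point of $V(v)$, so $u^{-1}V(v)$ is at distance at least $\eta$ from $u^{-1}\xi$. Hence $\xi\notin V(v)$, and there is a constant $K_0$ such that
\begin{equation}\label{eq:line}
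\text{a falling line ending in $V(v)$ crosses the depth of $v$ within distance $K_0$ of $v$.}
\end{equation}

(i) By \eqref{eq:line}, touching vertices are within distance $2K_0$, and a compact subset of $\partial G\smallsetminus\{\xi\}$ meets finitely many cells of a given row. These cells cover $\partial G\smallsetminus\{\xi\}$ by Lemma~\ref{lem:depth}(i), and this set is connected by Theorem~\ref{thm:boundary}. So the fertile vertices form a connected set. Given a vertex $g$, choose $\zeta$ such that $g^{-1}\zeta$ is at distance at least half the diameter of $\partial G$ from $g^{-1}\xi$. A falling line ending at $\zeta$ crosses the row of $g$ at a fertile vertex, at bounded distance from $g$.

(ii), (iii) The continuum $V(v)$ is covered by the cells of the elements of $U(v)$, so $U(v)$ is connected. If $v$ and $v'$ touch, a common point of their cells gives an element of $U(v)\cap U(v')$. For $w\in U(v)$, a falling line ending in $V(v)\cap V(w)$ shows, with \eqref{eq:line} and Lemma~\ref{lem:depth}(ii), that $d(P(w),v)\leq 2K_0+c$.

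Suppose that $v,v'$ do not touch, and let $w\in U(v)$, $w'\in U(v')$. Take falling lines $\alpha,\alpha'$ ending in $V(v)\cap V(w)$ and $V(v')\cap V(w')$, and crossing the row of $v$ at time $0$. We claim that $d(\alpha(t),\alpha'(t))>c$ for some $t\in[0,t_0]$, where $t_0$ is a constant. If $d(v,v')>2K_0+c$ we take $t=0$. Otherwise there are finitely many possibilities for the pair of disjoint compact sets $v^{-1}V(v)$, $v^{-1}V(v')$. So the visual distance between the endpoints of $v^{-1}\alpha$ and $v^{-1}\alpha'$ is bounded below, and the claim follows. Now Lemma~\ref{lem:depth}(ii) gives $d(\alpha(L),\alpha'(L))\geq 2(L-t_0)$, whence $d(w,w')\geq 2L-2t_0-2K_0$. The same argument, applied to two points realizing the diameter of $v^{-1}V(v)$, bounds the diameter of $U(v)$ from below.
\end{proof}

From now on $L=100K$.

\section{Substitutions along horospheres}\label{sec:subst}

\subsection{Definition}

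Our configurations record at each $g\in G$ the differences $h(gs)-h(g)$, for the generators $s$, and the residue of $h(g)$ modulo $L$. Since relators have length at most $R_0$, the data which come from depth functions are characterized by a local rule. In addition each vertex carries a label from a finite set. The {\bf $r$-view} of a vertex $g$ is the set of vertices of its row within distance $r$ of $g$, with their germs and labels, translated by $g^{-1}$.

By Lemma~\ref{lem:depth}(iv), the germs along a row determine the depth function below it. In particular, for $r$ large enough, the $r$-view of $g$ determines the vertices $v$ with $P(v)=g$ and their germs. We always take $r$ that large.

\begin{defn}
A {\bf horospherical substitution} consists of a finite set of labels, a {\bf constraint} on the $r$-views of vertices, and a {\bf rule} which computes the label of a vertex $v$ from $P(v)^{-1}v$ and the $r$-view of $P(v)$. We require that some labelled row satisfies the constraint at all its vertices, and that whenever a row does so, the row computed from it does too.
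\end{defn}

The configurations which obey the rule and the constraint form an SFT. It is nonempty, because iterating the rule from one row fills a region containing arbitrarily large balls. When a rule has to choose among finitely many local objects, it takes the first one in a fixed order on their positions relative to the vertex in charge.

Fix $R\geq r+30K$, and call {\bf state} of a vertex its $R$-view. A {\bf successor} of a vertex $g$ is a vertex $v$ of the next row such that $d(P(v),g)\leq 20K$.

\begin{lem}\label{lem:state}
\begin{enumerate}[(i)]
\item The state of a vertex determines the relative positions and the states of its successors.
\item Let $W\subset G$ be finite and let $v$ be a vertex. For all large $j$, the configuration on $W$ is determined by the position and the state of any vertex $g$ of the row of $P^j(v)$ with $d(g,P^j(v))\leq 10K$.
\end{enumerate}
\end{lem}

\begin{proof}
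Let $v$ be a successor of $g$, and $v'$ a vertex in the $R$-view of $v$. By Lemma~\ref{lem:depth}(ii) and (iii), each vertex in the $r$-view of $P(v')$ is at distance at most $\max\{r,\,R-2L+c,\,20K\}+2c\leq R$ from $g$. This proves (i). For (ii), consider the vertices in a large neighborhood of $W$. For large $j$, their iterates under $P$ reach the row of $g$ within distance $c$ of $P^j(v)$. So they are iterated successors of $g$, and their states determine the configuration on $W$.
\end{proof}

\subsection{Terminal components}

A {\bf terminal component} of a finite oriented graph is a strongly connected component which no edge leaves.

\begin{lem}\label{lem:terminal}
Given a horospherical substitution, there is a set $C=C_0\sqcup\dots\sqcup C_{m-1}$ of states with the following property. Adding the constraint that all states lie in $C$ gives again a horospherical substitution. In each of its configurations, the set of states seen in a row is exactly one of the $C_i$, and the set seen in the next row is $C_{i+1}$ (indices modulo $m$).
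\end{lem}

\begin{proof}
Consider the graph of the states which occur in configurations, with an edge from the state of a vertex to the state of each of its successors. Every vertex is within distance $K$ of a fertile one, so it has successors. Let $C$ be a terminal component, and $C_0,\dots,C_{m-1}$ its cyclic classes. The new constraint is preserved by the rule, since $v$ is a successor of $P(v)$.

Take a vertex $g$ with state in $C$, and a falling ray starting in its row within distance $K$ of $g$. By Lemma~\ref{lem:depth}(ii), all the vertices in a given ball far enough along this ray are iterated successors of $g$, whatever its radius. So the new constraint holds on arbitrarily large balls, and hence in some configuration.

In such a configuration, two vertices of a row are iterated successors of a common vertex, so their states lie in the same class $C_i$. For large $j$, every state of $C_i$ is reached from every other by a path of length $jm$. By Lemma~\ref{lem:state}(i), applied from a vertex $jm$ rows higher, all the states of $C_i$ occur in the row.
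\end{proof}

\subsection{Colors}

Our first labels are {\bf colors}, taken in an ordered set with as many elements as a ball of radius $K$. The constraint is that distinct vertices of a row within distance $K$ have distinct colors. To color the next row, give each vertex $v$ a name, consisting of the color of $P(v)$ and the element $P(v)^{-1}v$. If $d(v,v')\leq K$ then $d(P(v),P(v'))\leq c$, so distinct vertices within distance $K$ have distinct names. Go through the finitely many names in order, and give each vertex the first color not yet used within distance $K$. This is a rule of bounded range, and it preserves the constraint.

\section{Sheets}\label{sec:sheets}

\subsection{Strands}

A {\bf segment} is a fertile vertex, or an ordered pair of distinct touching vertices. Its position and its state are those of its first vertex. A {\bf strand} is a sequence of at least three segments of a row, indexed by an interval of $\Z$ and marked alternately even and odd, whose ends (if any) are even. The segments which are not ends are {\bf interior}.

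We add labels which describe a family of strands in each row, each vertex pointing to the previous and the next one. The constraint is that the segments are disjoint, and that two distinct segments touch if and only if they are consecutive in a strand. A row with no strand satisfies it. For a segment $A$ we write $U(A)$ for the union of the $U(v)$, $v\in A$; it is connected. The rule has two parts.

\medskip

\underline{Refinement}. Let $(A_i)$ be a strand. For each odd $A_i$, let $r_i$ be a shortest path in $U(A_i)$ from a vertex touching $U(A_{i-1})$ to a vertex touching $U(A_{i+1})$. Then, for each interior even $A_i$, let $r_i$ be a shortest path in $U(A_i)$ from a vertex touching $r_{i-1}$ to a vertex touching $r_{i+1}$. These paths exist by Lemma~\ref{lem:cells}. Since $U(A_{i-1})$ and $U(A_{i+1})$ are at distance at least $199K$, each $r_i$ has more than $150$ vertices.

By minimality, an odd path $r_i$ is disjoint from $U(A_{i\pm1})$ and touches these sets only at its respective extremities. For the same reason, an even path touches the two adjacent odd paths only at its respective extremities. If $|i-j|\geq2$, then $r_i$ and $r_j$ do not touch, by Lemma~\ref{lem:cells}(iii). So the concatenation of the $r_i$ is a path in which distinct vertices touch only when they are consecutive.

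Cut each $r_i$ into one-vertex segments, grouping the last two vertices if necessary, so that the number of segments is even, except for the last interior $A_i$ of the strand, for which we make it odd. Mark them alternately, starting with even. These segments are the {\bf children} of $A_i$. Each interior segment has at least $100$ children, the ends have none, and all these children form a strand.

\medskip

\underline{Birth}. Go through the colors in order, and declare a fertile vertex to be a {\bf seed} if it touches neither a strand nor an earlier seed. For each seed $v$, the set $U(v)$ is connected and has diameter greater than $K$. So it contains a path of three vertices whose extremities do not touch. We make it a new strand, whose segments have no parent.

\medskip

By Lemma~\ref{lem:cells}(iii), the strands produced by different strands or seeds do not touch, so the constraint is preserved. Local labels could describe a strand closed up into a cycle. But such a cycle would come from a shorter one in the preceding row, so none occurs in a configuration.

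\begin{lem}\label{lem:anc}
Write $A^{(j)}$ for the $j$-th ancestor of a segment $A$, when it exists. Then $d(A^{(j)},P^j(A))\leq 3K$. If $A,B$ lie in the same row and $j$ is large enough in terms of $d(A,B)$, then $A^{(j)}$ and $B^{(j)}$, if both exist, are equal or consecutive.
\end{lem}

\begin{proof}
We have $d(A^{(1)},P(A))\leq 2K$, and the first assertion follows by induction from Lemma~\ref{lem:depth}(ii). For large $j$ it gives $d(A^{(j-1)},B^{(j-1)})\leq 7K$. By Lemma~\ref{lem:cells}(iii), the segments $A^{(j)}$ and $B^{(j)}$ touch.
\end{proof}

\subsection{Runs}

We shall need every state met along a sheet to come back all over that sheet. We obtain this by keeping only some parts of the strands.

Apply Lemma~\ref{lem:terminal} to the substitution formed by the colors and the strands, and call its states {\bf coarse states}. Every row contains a strand or a seed, so strands do occur. Consider the graph of the coarse states of interior segments, with an edge from the state of a segment to the state of each of its interior children. Let $D$ be a terminal component. A segment with coarse state in $D$ is not next to an end of its strand, because its coarse state is also that of some descendant of its $50$th child. Hence all its children are interior, and have their coarse states in $D$.

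We add one more label, which declares some segments {\bf active}. The constraint is that active segments have their coarse states in $D$. An active segment is {\bf inner} if its two neighbors are active. The rule makes active
\begin{itemize}
\item all the children of an inner segment;
\item all the children, except the first and the last, of an inactive segment with coarse state in $D$;
\end{itemize}
and no other segment. A {\bf run} is a maximal sequence of consecutive active segments. The children of the ends of a run are inactive. So each run either consists of all the children of the inner segments of one run, or is a finite {\bf newborn} run, produced by the second clause.

Apply Lemma~\ref{lem:terminal} to this larger substitution. From now on ``state'' refers to it, with its own radius $R$. Each configuration contains all the coarse states of $D$, hence contains runs. Consider the graph of the states of inner segments, with an edge from the state of a segment to the state of each of its inner children. A segment is {\bf deep} if its state lies in a terminal component of this graph. As above, all the children of a deep segment are inner and deep.

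\begin{lem}\label{lem:deep}
There is an integer $M$ such that, if $A$ and the three segments on each side of $A$ are active, then all the descendants of $A$ of generation $M$ are deep.
\end{lem}

\begin{proof}
Let $B$ be such a descendant. We first show that, for large $M$, the state of $B$ is determined by the coarse state of $A$ and the place of $B$ among the descendants of $A$. All the vertices within distance $R$ of $B$ are iterated successors of $A$, so their coarse states are determined. It remains to decide whether a segment $E$ within distance $R$ of $B$ is active. Unwinding the rule, this depends only on the segments lying at most two places away from the ancestors of $E$. Below the row of $A$, these are iterated successors of $A$ by Lemma~\ref{lem:anc}. If $E$ has fewer than $M$ ancestors, we arrive at a strand produced by a seed, which is inactive. Otherwise $E^{(M)}$ is equal or consecutive to $A$, and we arrive at segments at most three places away from $A$, which are active. This proves the assertion.

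Every descendant of $A$ is active and has three active segments on each side. Let $B'$ be a descendant of $B$. Since $D$ is strongly connected, $B'$ has a descendant $A'$ with the coarse state of $A$. The descendant of $A'$ which corresponds to $B$ has the state of $B$. So the state of $B$ can be reached from every state that it reaches, which means that $B$ is deep.
\end{proof}

\subsection{The skeleton}

We now pass to a power of the substitution. Let $N$ be a large multiple of the integer $m$ of Lemma~\ref{lem:terminal}. We record $h$ modulo $NL$, and ask that the rows of depth divisible by $NL$ have their states in $C_0$. From now on, ``row'' means one of these rows, and ``segment'' means an active segment. The parent of a segment is its $N$-th ancestor, provided that this ancestor and all the intermediate ones are inner; otherwise it has no parent. Children are defined accordingly. We call the resulting SFT the {\bf skeleton}, and denote it by $Y$.

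\begin{prop}\label{prop:skel}
Let $q$ be an integer. For a suitable $N$, the skeleton $Y$ is nonempty and has the following properties.
\begin{enumerate}[(i)]
\item Every state of $C_0$ occurs in every row of every configuration. The state of a segment determines the relative positions and the states of its children and of the children of its neighbors. If $W\subset G$ is finite and a segment has infinitely many ancestors, then the position and the state of any high enough ancestor determine the configuration on $W$.
\item Either a run is finite and its segments have no parent, or it consists of all the children of the segments of one run, in order. A segment has infinitely many ancestors if and only if its run is infinite. Two such segments have equal or consecutive ancestors in all high enough rows.
\item Every row contains deep segments. The children of a deep segment are deep, and the ends of runs are not deep. All but finitely many segments of an infinite run are deep, and all of them are if the run is bi-infinite.
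\item The children of a deep segment can be divided into at least $q$ consecutive blocks, each of which contains all the states that occur among these children.
\item An element of $G$ which fixes a configuration and preserves each of its rows is trivial.
\end{enumerate}
\end{prop}

\begin{proof}
Property (i) follows from Lemmas \ref{lem:state}, \ref{lem:terminal} and \ref{lem:anc}. For (ii), note that a finite run is strictly longer than the run of its parents, so it cannot have infinitely many ancestors. The rest of (ii) follows from the description of runs and Lemma~\ref{lem:anc}. Property (iii) follows from (i) and Lemma~\ref{lem:deep}.

For (iv), write $N=N_1+N_2$, where $N_1$ and $N_2$ are multiples of $m$ and of the periods of all the terminal components which define deep segments. Group the children of a deep segment according to their ancestor of generation $N_1$. There are at least $100^{N_1}$ groups. If $N_2$ is large, each group contains all the states of one and the same cyclic class, and no other state.

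Let $g$ be as in (v), and let $v$ be a vertex. Then $g$ commutes with $P$, so $d(P^j(v),gP^j(v))\leq c$ for large $j$. These two vertices have the same color. Hence they are equal, and $g=1$.
\end{proof}

\section{The subshift $X$}\label{sec:X}

\subsection{A minimal Turing machine}

Consider a Turing machine with a set $Q$ of control states and a tape alphabet $\Sigma$, which never halts and whose head moves one cell to the left or right at each step. If we keep the head at the origin and move the tape, the machine defines a continuous map $f$ of $Q\times\Sigma^{\Z}$.

\begin{thm}[Cassaigne--Ollinger--Torres-Avil\'es \cite{COT}, see also {\cite[Section~1.3]{CS}}]
There is such a machine, with four control states and three symbols, for which $f$ is a minimal homeomorphism.
\end{thm}

We fix this machine. We regard the two halves of the tape as two {\bf stacks}. The {\bf register} is the pair formed by the control state and the symbol under the head. The register determines the next {\bf step}: the machine changes its control state, pushes a symbol on one stack, and pops the other. The popped symbol enters the register. The {\bf trace} of a bi-infinite orbit is its sequence of registers. In an orbit, the {\bf birth} of a stack entry is the step at which it was pushed, if there is one. A stack is {\bf renewed} if all its entries, at all times, have a birth.

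\begin{lem}\label{lem:machine}
\begin{enumerate}[(i)]
\item No trace is periodic.
\item In every orbit, at least one of the two stacks is renewed.
\item The control state determines the stack on which the preceding step pushed.
\item Prescribe a register and finitely many top entries of each stack. Every orbit has these data at some time at which all the prescribed entries have a birth.
\end{enumerate}
\end{lem}

\begin{proof}
Since $f$ has no periodic point, the head visits infinitely many cells, both in the future and in the past. The second fact gives (ii). By the first, a trace determines the initial contents of one of the stacks, so there are infinitely many traces. As the traces form a minimal subshift, this gives (i). If two steps led to the same control state and pushed on different stacks, some point would have two preimages under $f$; this gives (iii).

For (iv), start from a constant tape. By minimality, the forward orbit reaches a point which has the prescribed data, and in which the next entry of each stack differs from the initial symbol. These two cells have been visited, so all the prescribed entries have been pushed. This finite computation takes place for all starting points in an open set, and every orbit visits this set.
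\end{proof}

\subsection{The local rules}

We use three {\bf letters} $\la,\lb,\lo$. Let $t_1,\dots,t_{24}$ be the words $xyz$ in these letters with $(x,z)\neq(\la,\lb)$, and put
$$w=\lo\lo\;t_1\;\lo\lo\;t_2\;\lo\lo\cdots\lo\lo\;t_{24}\;\lo\lo\;\la\,|\,\lb\;\lo\lo .$$
The bar is not a letter: it marks a position, called the {\bf slot}. The following property is immediate.
\begin{itemize}
\item[$(*)$] In a concatenation of copies of $w$, with at most one letter inserted in each slot, the inserted letters are exactly those whose left neighbor is $\la$ and whose right neighbor is $\lb$.
\end{itemize}
The words $t_i$ play no part in $(*)$. They are there to imitate exceptional configurations.

Take the skeleton $Y$ with $q=4|w|+10$. Among the children of each deep segment we choose, as a function of its state, $|w|$ {\bf posts} which carry the letters of $w$ in order, and one {\bf heir} located at the slot. By Proposition~\ref{prop:skel}(iv) we can give them all the same state, leave three full blocks between any two of them, and avoid the first and the last block. A child is {\bf plain} if neither it nor its two neighbors is a post or an heir. Between any two consecutive posts there are plain children in all the states which occur among the children.

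A configuration of $X$ is a configuration of $Y$ decorated according to the three rules below. We number its rows downwards by consecutive integers.

\begin{enumerate}
\item[(R1)] Each fertile vertex carries a register, and touching vertices carry the same one. By Lemma~\ref{lem:cells}(i), row $n$ thus has a single register, which defines {\bf step $n$}. The control state of row $n+1$ is the one prescribed by step $n$. The symbol in the register of row $n+1$ is called the symbol popped at step $n$.

\item[(R2)] A deep segment may carry one {\bf token}, which consists of a stack, a letter and a symbol of $\Sigma$. Other segments carry none. Every segment carries a left and a right {\bf signal}, which are letters. Let $j$ be the stack popped at step $n$, and let $B$ follow $A$ in a run of row $n$. If $A$ carries a token of stack $j$, the left signal of $B$ is the letter of this token. Otherwise it is the left signal of $A$. Right signals obey the symmetric rule. At an end of a run both signals are $\lo$.

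\item[(R3)] In row $n$, a token of the popped stack {\bf dies} if the signals of its segment are not $(\la,\lb)$, and its symbol must then be the popped symbol. Every other token is handed down to the heir of its segment. Each post of each deep segment of row $n$ receives a new token, made of the stack on which step $n$ pushes, the letter of the post, and the pushed symbol. Row $n+1$ has no other token.
\end{enumerate}

These rules are local, so $X$ is an SFT. A {\bf thread} is a maximal sequence of tokens, each handed down from the preceding one. A thread is either created at some step, or {\bf ancient}, that is, present in all high enough rows.

\subsection{The stacks}

A pop at step $n$ is {\bf matched} with a push on the same stack at step $m<n$ if the pushes and pops of this stack strictly between $m$ and $n$ are well parenthesized.

\begin{lem}\label{lem:stack}
Suppose that the pop at step $n$ is matched with a push on stack $j$ at step $m$.
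\begin{enumerate}[(i)]
\item The threads of stack $j$ in row $n$ are those of row $m+1$. At step $n$, the ones created at step $m$ die and the others survive.
\item Let $A$ be a segment of row $n$. If $A$ has no deep ancestor in row $m$, its signals are $(\lo,\lo)$. Otherwise they are the letters of the nearest tokens of stack $j$ on each side of $A$ among the descendants of this ancestor, or $\lo$ when there is none. So they depend only on the state and the token of this ancestor, and on the place of $A$ among its descendants.
\end{enumerate}
\end{lem}

\begin{proof}
We use induction on $n-m$. The steps strictly between $m$ and $n$ split into matched intervals for stack $j$, and each of these leaves the set of threads of stack $j$ unchanged. Hence the tokens of stack $j$ along a run of row $n$ spell a concatenation of copies of $w$, one for each deep ancestor in row $m$. A letter is inserted in the slot exactly when this ancestor carries a token of stack $j$. By Proposition~\ref{prop:skel}(iii), there are infinitely many copies in each direction in which the run is infinite. So the signals of a segment are the letters of the nearest tokens of stack $j$, or $\lo$ if the run ends first. Now (i) follows from $(*)$, and (ii) from the fact that $w$ begins and ends with $\lo$.
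\end{proof}

\begin{prop}\label{prop:aperiodic}
The SFT $X$ is nonempty, the registers of each of its configurations form a trace, and $G$ acts freely on it.
\end{prop}

\begin{proof}
Take a configuration of $Y$, and write a trace on its rows. Put no token in row $0$, and compute the following rows by (R3), taking as signals the letters of the nearest tokens of the popped stack, or $\lo$ when there is none. At a pop matched with a step $m\geq0$, the proof of Lemma~\ref{lem:stack} shows that the rules hold. At any other pop there is no token of the popped stack. So the rules hold on arbitrarily large balls, and $X\neq\emptyset$.

Let $x\in X$. Every row has deep segments, so every step creates threads. By Lemma~\ref{lem:stack}(i) and (R3), a matched pop returns the symbol that was pushed. Given a finite interval of steps, fill the stacks with the symbols returned by the pops which are not matched inside this interval. The machine then reproduces the registers of $x$ on the interval. By compactness these registers form a trace.

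An element of $G$ which fixes $x$ changes the depth by a constant, so it shifts the rows. By Lemma~\ref{lem:machine}(i) it preserves each row, and by Proposition~\ref{prop:skel}(v) it is trivial.
\end{proof}

\section{Minimality}\label{sec:proof}

\begin{prop}\label{prop:minimal}
The SFT $X$ is minimal.
\end{prop}

\begin{proof}
Let $x,x'\in X$ and let $W\subset G$ be finite. We look for a translate of $x|_W$ in $x'$. Number the rows of $x$ so that those which meet $W$ have their numbers in $[0,T]$, and fix an orbit of the machine which has the trace of $x$.

\medskip

\underline{What has to be reproduced}. A segment of $x$ is {\bf visible} if it lies in $W$. A step in $[0,T]$ is {\bf free} if its pop is not matched in $x$. By Lemma~\ref{lem:stack}(i), a token of the stack popped at a free step $n$, lying in row $n$, belongs to an ancient thread.

Choose $n_1\leq0$ such that all the other pops in $[0,T]$ are matched with steps $\geq n_1$. Let $\A$ be the finite set formed by the visible segments and their ancestors in the rows $\geq n_1$. By Lemma~\ref{lem:stack}(ii), it is enough to reproduce
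\begin{itemize}
\item the skeleton on a large finite neighborhood $W'$ of $W\cup\A$, and the registers of the rows $n_1,\dots,T$;
\item the tokens on $\A$;
\item the signals of the visible segments at the free steps.
\end{itemize}
We take $W'$ large enough to show the whole ancestry of the segments of $\A$ which lie in finite runs.

\medskip

\underline{The reference line}. By Proposition~\ref{prop:skel}(ii), either $x$ has no infinite run, or each row has exactly one. In the second case, either all of them have an end, or all are bi-infinite. We distinguish four cases, and in each we choose a sequence $(A_m)$, with $A_m$ in row $m$, defined for all small enough $m$.

\begin{description}
\item[Case 0.] There is no infinite run. The $A_m$ are the iterates of a vertex under $p$ which lie in the rows.
\item[Case 1.] The infinite runs have an end. The $A_m$ are the ancestors of one of these ends. They are not deep.
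\item[Case 2.] The infinite runs are bi-infinite, and there is no ancient thread. The $A_m$ are the ancestors of any segment of such a run. They are deep.
\item[Case 3.] The infinite runs are bi-infinite, and there is an ancient thread. The $A_m$ are the segments which carry it.
\end{description}

An ancient thread runs along heirs. The neighbors of an heir are deep and are not heirs. So Proposition~\ref{prop:skel}(ii) shows that there is no ancient thread in Case~1, and only one in Case~3. There is none in Case~0.

We choose $n_0<n_1$ so small that:
\begin{enumerate}[(a)]
\item the position and the state of $A_{n_0}$ determine the skeleton on $W'$ (Proposition~\ref{prop:skel}(i), or Lemma~\ref{lem:state}(ii) in Case~0);
\item if a segment of $\A$ lies in an infinite run, then its ancestor in each row $m\leq n_0+1$ is $A_m$ or a neighbor of $A_m$, and it is $A_m$ in Case~3;
\item the other segments of $\A$ have no ancestor in row $n_0$;
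\item the threads which meet $\A$ and are not ancient are created at steps $\geq n_0$.
\end{enumerate}

In Case~3, let $j$, $\theta$ and $s$ be the stack, the letter and the symbol of the ancient thread. We select an entry $e$ of stack $j$ at time $n_0$, which will be responsible for this thread in $x'$.
\begin{itemize}
\item If the thread dies at a step $\leq T$, let $e$ be the entry popped at that step. Its symbol is $s$. By Lemma~\ref{lem:stack}(i) this pop is not matched, so $e$ has no birth and stack $j$ is not renewed.
\item If the thread survives step $T$ and stack $j$ is not renewed, let $e$ be any entry which is not popped up to step $T$.
\item If stack $j$ is renewed, the thread survives step $T$. The entries of stack $j$ at time $T+1$ have arbitrarily early births. So we may choose $n_0$ in such a way that one of them is pushed at step $n_0-1$, and we call this entry $e$.
\end{itemize}

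\medskip

\underline{Choice of a row in $x'$}. Consider the register and the stacks at time $n_0$. In Case~3, change the symbol of $e$ to $s$; this does not affect the trace up to row $T+1$. Prescribe the register, and enough top entries to determine this part of the trace and to include $e$. By Lemma~\ref{lem:machine}(iv), we can number the rows of $x'$ so that an orbit with the trace of $x'$ has these data at time $n_0$, and all the prescribed entries have a birth. Let $n_*<n_0$ be smaller than all these births. The configurations $x$ and $x'$ now have the same registers in the rows $n_0,\dots,T+1$.

Each free step $n$ pops a prescribed entry. Let $b(n)$ be its birth in $x'$; the $b(n)$ are distinct and lie in $[n_*,n_0)$. In Case~3, let $b$ be the birth of $e$ in $x'$. We claim that, for a free step $n$,
\begin{equation}\label{eq:order}
b(n)\geq b\iff\text{step $n$ pops stack $j$ and the ancient thread is present in row $n$ of $x$.}
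\end{equation}
If stack $j$ is not renewed, the other stack is, by Lemma~\ref{lem:machine}(ii). So all free steps pop stack $j$, and both sides say that the popped entry is $e$ or lies above $e$. If stack $j$ is renewed, all free steps pop the other stack. Moreover $b=n_0-1$ by Lemma~\ref{lem:machine}(iii), so both sides are false.

Call a free step {\bf blank} if we are in Case~2, or in Case~3 with $b(n)<b$. At a blank step $n$, the infinite run of row $n$ of $x$ has no token of the popped stack. So its signals are constant along it, and we denote them by $(\ell_n,r_n)$.

\medskip

\underline{Choice of a place in $x'$}. In Case~0, let $A'_{n_0}$ be any vertex of row $n_0$ of $x'$ with the state of $A_{n_0}$. In the other cases, start from a segment $A'_{n_*}$ of row $n_*$ of $x'$ with the state of $A_{n_*}$. Both choices are possible by Proposition~\ref{prop:skel}(i). For $n_*\leq m<n_0$ we choose a child $A'_{m+1}$ of $A'_m$ which has the state of $A_{m+1}$, as follows.
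\begin{itemize}
\item In Case~1 we take the child which corresponds to $A_{m+1}$.
\item In Case~2, and in Case~3 when $m<b$, we take a plain child. If $m=b(n)$ for a blank step $n$, we take it between two consecutive posts which belong to one of the words $t_i$ and have the letters $\ell_n,r_n$. This is possible because $\ell_nr_n\lo$ is one of the $t_i$.
\item In Case~3 when $m=b$, we take a post with the letter $\theta$. If the ancient thread dies at a step $\leq T$, with signals $(\ell,r)$, then $\ell\theta r$ is one of the $t_i$, and we take the middle post of this word.
\item In Case~3 when $m>b$, we take the heir.
\end{itemize}
The last two choices give the required state, because $A_{m+1}$ is the heir of $A_m$, and the posts have the same state as the heir.

\medskip

\underline{Comparison}. Identify $x$ and $x'$ by the translation which sends $A_{n_0}$ to $A'_{n_0}$. By (a), their skeletons agree on $W'$. Below row $n_0$, the ancestors of the segments of $\A$ have the same states in $x$ and $x'$, and the same ones are posts or heirs. For the ancestors in row $n_0+1$ this follows from (b): each is a child of $A_{n_0}$, or a first or last child of a neighbor.

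Thus the threads created at steps $\geq n_0$ put the same tokens on $\A$ in $x$ and $x'$, since by Lemma~\ref{lem:stack}(i) their lifetimes depend only on the registers. By (b) and (c), an older thread of $x'$ which meets $\A$ passes through $A'_{n_0}$ or one of its neighbors. In Cases 1 and 2 these segments are neither posts nor heirs, so there is no such thread. In Case~3 there is exactly one through $A'_{n_0}$, namely the one created at step $b$. It has the stack $j$, the letter $\theta$ and the symbol $s$, and it dies when $e$ is popped. So it coincides with the ancient thread of $x$ in the rows $n_0,\dots,T$. With (d), we conclude that the tokens on $\A$ agree.

It remains to compare the signals of a visible segment $B$ at a free step $n$. In $x'$ the pop at step $n$ is matched with step $m=b(n)$, so Lemma~\ref{lem:stack}(ii) applies.

If $B$ lies in a finite run of $x$, this run has no token of the popped stack, so the signals of $B$ in $x$ are $(\lo,\lo)$. In $x'$ the segment $B$ has no ancestor in row $m$, and we get $(\lo,\lo)$ again. Suppose now that $B$ lies in the infinite run of $x$. By (b), its ancestor in row $m+1$ of $x'$ is $A'_{m+1}$ or a neighbor of $A'_{m+1}$.

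In Case~1, the run of $B$ in $x$ has an end and no token of the popped stack, so the signals are $(\lo,\lo)$. In $x'$, the ancestor of $B$ in row $m+1$ is either a child of $A'_m$, which is not deep, or a first or last child. In both situations the signals are $(\lo,\lo)$.

If step $n$ is blank, this ancestor lies between two consecutive posts with the letters $\ell_n,r_n$, away from the slot. So the signals of $B$ in $x'$ are $(\ell_n,r_n)$, as in $x$.

Finally, suppose that we are in Case~3 and $m\geq b$. By \eqref{eq:order}, step $n$ pops stack $j$ and the ancient thread is present in row $n$. In both $x$ and $x'$, its token is the only token of stack $j$ among the descendants of $A_{n_0}$ in row $n$, and $B$ is one of these descendants. So it suffices to compare the signals on this token. If $m>b$ the thread survives step $n$, and these signals are $(\la,\lb)$ in both configurations. If $m=b$ it dies, and they agree by our choice of the post.

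Hence $x|_W$ occurs in $x'$.
\end{proof}

\begin{thm}\label{thm:main}
A hyperbolic group has a minimal strongly aperiodic subshift of finite type if and only if it has at most one end.
\end{thm}

\begin{proof}
The one-ended case is given by Propositions \ref{prop:aperiodic} and \ref{prop:minimal}. For a finite group, take the orbit of an injective configuration. Conversely, Cohen \cite{Co} proved that a finitely generated group with at least two ends has no strongly aperiodic SFT.
\end{proof}

\begin{rem}
The point $\xi$ of Lemma~\ref{lem:depth} defines a continuous equivariant map from $X$ to $\partial G$. So $X$ carries no invariant probability measure, unlike the hull of a primitive substitution of the Euclidean plane.
\end{rem}

\section{Appendix}

We prove Lemma~\ref{lem:depth}. The arguments are classical, see \cite{Ca,CP}.

\begin{proof}
(i) On a ball of radius $R_0$ the function $h$ is, up to a constant, the distance from an element $o$ outside the ball. So every element has a neighbor of smaller depth, and a rising path inside the ball is the beginning of a geodesic to $o$. Let $u,u'$ have the same depth, with $d(u,u')\leq\delta+1$. By thinness, rising paths of length $\delta+1$ from $u$ and $u'$ end within distance $\delta$ of each other. Repeating this, we see that rising rays from $u$ and $u'$ stay at bounded distance. This applies to rays starting at adjacent elements, after one step of the deeper one if necessary. Hence all rising rays have the same endpoint $\xi$. If $y_i$ converges to $\zeta\neq\xi$, the rising rays from the $y_i$ all meet a fixed ball. A subsequence converges to a geodesic line from $\xi$ to $\zeta$, which is falling.

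(ii) The rays $\gamma,\gamma'$ are asymptotic, so their union is approximated by a tree, up to errors which depend only on $\delta$. That is, there are $s,s'\geq0$ such that $\gamma(s+u)$ is close to $\gamma'(s'+u)$ for $u\geq0$, and $d(\gamma(t),\gamma'(t'))$ is close to $(s-t)+(s'-t')$ for $t\leq s$ and $t'\leq s'$. Since $h$ is $1$-Lipschitz, $s-s'$ is bounded. So there is a constant $c_0$ such that
$$\big|\,d(\gamma(t),\gamma'(t))-\max\{d(\gamma(0),\gamma'(0))-2t,\,0\}\,\big|\leq c_0 .$$

(iii) Take rising rays from $g,g',g''$, and let $t$ be the least integer such that $2t\geq\max\{d(g,g'),d(g',g'')\}$. At time $t$ the first and the third ray are within distance $2c_0$. By the last inequality, $d(g,g'')\leq 2t+3c_0$.

(iv) Let $h,h'$ be depth functions which agree on the ball of radius $c_0+2$ centered at $g$. Suppose that some path from $g$ is falling for $h$ but not for $h'$. Take a shortest one, and let $y$ be its last element. Then $y$ lies outside the ball, $h(g)\leq h'(y)<h(y)$, and $y$ is within distance $2$ of an earlier element of the path with the same $h'$-depth. So a path from $y$ which is rising for $h'$ reaches the depth $h(g)$ at an element $z$ with $d(z,g)\leq c_0+2$. Then $h(y)\leq h(z)+d(z,y)=h'(y)$, a contradiction.

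Thus any integer $c\geq 3c_0+2$ has the required properties.
\end{proof}

\end{document}
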